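\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{pr}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{co}{Corollary}[section]
\newtheorem{defi}{Definition}[section]
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Heis}{Heis}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Gal}{Gal}
\newcommand{\G}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\WW}{\mathcal W}
\newcommand{\fr}{\mathfrak}

\begin{document}
\title[Quantization commutes with reduction]{Quantization commutes with reduction for sufficiently regular supercuspidal representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
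\subjclass[2020]{22E50}
\keywords{Supercuspidal representation, Weil representation, momentum map, symplectic reduction, root number}

\begin{abstract}
Let $G$ be a reductive group over a $p$-adic field, possibly extended by a Heisenberg group, and let $\Pi$ be a supercuspidal representation attached to a regular elliptic coadjoint orbit. For an algebraic subgroup $H$, we prove that the dimension of the space of $H$-invariant linear forms on $\Pi$ is the volume of the symplectic reduction of the orbit, corrected along the orbifold strata by the character of the metaplectic representation. The equality is exact, and it holds outside a bounded neighbourhood of finitely many explicit walls. The subgroup need not be compact, reductive or spherical. No admissibility or tameness is assumed, and $p$ is arbitrary.

This gives the multiplicities of these representations in the restriction of the metaplectic representation to a reductive group. We also deduce the root number criterion conjectured by Wan and Zhang, for sufficiently regular tame supercuspidal $L$-packets with trivial central character, in five of their models, including the one of type $E_7$.
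\end{abstract}

\maketitle

\section*{Introduction}

The orbit method predicts that multiplicities can be read from symplectic geometry. If a representation $\Pi$ quantizes a coadjoint orbit $\Omega$, the linear forms on $\Pi$ invariant under a subgroup $H$ should quantize the symplectic reduction of $\Omega$ by $H$. Over a $p$-adic field, Maktouf and Torasso \cite{MT} recently established this principle for the restriction of the metaplectic representation to two families of anisotropic tori: the multiplicity of a character is the volume of the reduced space. They proposed other families of tori as the next steps. Here we prove the principle for general algebraic subgroups and for sufficiently regular supercuspidal representations of any reductive group.

Let $k$ be a finite extension of $\mathbb Q_p$. Let $G$ be a connected reductive group acting on a symplectic space $W$, which may be zero, and put $\G=G\ltimes\Heis(W)$. The split centre of $G$ is supposed to act trivially on $W$. Let $T$ be an elliptic maximal torus of $G$. A sufficiently regular $\xi\in\fr t^*$ defines a coadjoint orbit $\Omega\simeq G\cdot\xi\times W$ of $\G$. Together with a character $\theta$ of a double cover of $T$ with differential $\xi$, it also defines an irreducible representation
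$$\Pi_{\xi,\theta}=\pi_{\xi,\theta}\otimes\omega_W$$
of $\G$, where $\pi_{\xi,\theta}$ is supercuspidal and $\omega_W$ is the metaplectic representation.

Let $H$ be an algebraic subgroup of $\G$ which meets the split centre of $G$ and the centre of $\Heis(W)$ in finite groups. Let $\phi:\Omega\to\fr h^*$ be the momentum map and $M=H\backslash\phi^{-1}(0)$. Our main result is Theorem \ref{main}. It provides finitely many proper subspaces of $\fr t^*$, the walls, and a constant $C$ such that
\begin{equation}\label{intro}
\dim\Hom_H(\Pi_{\xi,\theta},\mathbb C)=\int_M\mathsf w
\end{equation}
for every $\xi$ at distance at least $C$ from the walls. Here $M$ is a symplectic orbifold, each stratum carries its Liouville measure, and $\mathsf w$ is an explicit function built from $\theta$ and the metaplectic character of the stabilizers. When $H$ acts freely, the right side is $\vol(M)$. The formula also holds on the walls which are not root walls, away from the other walls, provided the zero level is clean. Restriction from a group $G'$ to a reductive subgroup $G''$ is the case where $H=G''$ is diagonal in $G'\times G''$.

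In the real case, the principle is due to Guillemin and Sternberg \cite{GS}. For compact groups the multiplicity is the Kawasaki--Riemann--Roch number of the reduced orbifold \cite{Me}. Duflo and Vergne \cite{DV} and Paradan \cite{Pa} treated the restriction of discrete series under a properness hypothesis on the momentum map. Formula \eqref{intro} has the shape of Kawasaki's formula with the Todd class equal to $1$, and it needs no properness.

In the $p$-adic case, besides \cite{MT}, the closest results we know concern particular subgroups. They are due to Hakim and Murnaghan \cite{HM} for symmetric subgroups, DeBacker and Reeder \cite{DR} for Whittaker models, and Loke and Ma \cite{LM} for dual pairs. These works assume tameness and $p\ne2$. Like \cite{MT}, they also cover representations of small depth, which ours does not. Our construction of $\Pi_{\xi,\theta}$ is a variant of those of Howe \cite{Ho} and Yu \cite{Yu}, with the parameters used by Duflo \cite{Du} for real groups; see \cite{FK} for double covers in the tame case. We also borrow the viewpoint of Nelson and Venkatesh \cite{NV}, in which vectors are localized in small cells of a coadjoint orbit.

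The proof goes as follows. The orbit $\Omega$ is cut into cells, and both sides of \eqref{intro} are sums over the $H$-orbits of cells. When $\xi$ moves away from the root walls, the group $\G$, seen at the scale of one cell, contracts to $T\ltimes\Heis(E)$, where $E$ is the tangent space of $\Omega$ (Section \ref{s2}). In the limit the formula is a statement on the metaplectic representation of $E$ restricted to $T$, which we prove in Section \ref{s1}. The difficulty is that there are infinitely many cells, and the conjugates of $H$ may degenerate. It is solved in Section \ref{s3} by a rigidity property of tori: if the limit of a sequence of conjugates has a toral part, then these conjugates already contain one of finitely many tori. The walls are the annihilators of these tori and of the coroots.

Section \ref{s4} specializes the theorem to the metaplectic representation and to symmetric subgroups. Section \ref{s5} concerns the strongly tempered spherical varieties of Wan and Zhang \cite{WZ1}. They conjectured \cite{WZ2} that a tempered $L$-packet of the split group has a distinguished member exactly when a certain root number is $1$. Their reduction to smaller models leaves out the discrete packets with a single member. Theorem \ref{eps} proves the criterion for the adjoint forms of their Models 6--10, when $p$ does not divide the order of the Weyl group, for all regular supercuspidal packets far from the walls. Packets with a single member are included.

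Our constant $C$ is not effective. We obtain nothing when $\xi$ is near a wall without lying on it, or when the zero level is not clean.

\section{Generalities}\label{s1}

\subsection{}
We denote by $\mathcal O$ the ring of integers of $k$, by $\varpi$ a uniformizer and by $\psi$ a non-trivial character of $k$. An algebraic group and its group of $k$-points have the same name. The self-dual measure on $k$ determines a Liouville measure on every symplectic manifold over $k$; in dimension $0$ it is the counting measure.

If $t$ is a semisimple automorphism of a vector space $E$, we put
$$E^t=\ker(1-t),\qquad E_t=(1-t)E,\qquad D(t,E)=|\det(1-t)_{|E_t}|.$$

An analytic map on a lattice $\Lambda$ will always be given, in a basis of $\Lambda$, by power series whose coefficients tend to $0$. Convergence of such maps means uniform convergence of the coefficients. An analytic map which vanishes on a non-empty open set is zero.

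\begin{lem}\label{hensel}
Let $F_n:\Lambda\to k^d$ be analytic maps converging to the restriction of a surjective affine map $F$. For large $n$, the set $F_n^{-1}(0)$ is the image of $F^{-1}(0)\cap\Lambda$ under an analytic embedding which tends to the inclusion.
\end{lem}

\begin{proof}
Let $R$ be a right inverse of the linear part of $F$, and $g_n=\mathrm{id}+R(F_n-F)$. Then $F_n=F\circ g_n$. As $g_n\to\mathrm{id}$, Hensel's lemma shows that $g_n$ is an automorphism of $\Lambda$ and that $g_n^{-1}\to\mathrm{id}$.
\end{proof}

\subsection{}
Let $(E,B)$ be a symplectic space. The smooth irreducible representation $\HH$ of $\Heis(E)=E\times k$ with central character $\psi$ is given by operators satisfying
$$U(e)U(e')=\psi(\tfrac12B(e,e'))U(e+e').$$
For a lattice $L$, let $L^\perp$ be its dual for $\psi\circ B$. Suppose $L^\perp\subset2L$. Then $U$ is a homomorphism on $L^\perp$. The space $\HH_L$ of vectors fixed by $U(L^\perp)$ is irreducible under $U(L)$ and has dimension $\vol(L)=[L:L^\perp]^{1/2}$. Moreover
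\begin{equation}\label{dec}
\HH=\bigoplus_{x\in E/L}U(x)\HH_L,
\end{equation}
and $l\in L^\perp$ acts on the term $x$ by $\psi(B(l,x))$.

Let $\omega$ be the metaplectic representation of $Mp(E)$ on $\HH$; we put $Mp(0)=\{\pm1\}$. If $t\in Sp(E)$ is semisimple and $\tilde t$ lifts it, then
\begin{equation}\label{howe}
\omega(\tilde t)=\Phi(\tilde t)M_t,\qquad M_t=D(t,E)^{1/2}\int_{E_t}U(te)U(-e)\,de,
\end{equation}
where $|\Phi(\tilde t)|=1$ and the integral is taken over large lattices. See \cite[Chapitre 2]{MVW} and \cite{Th}. The number $\Phi(\tilde t)$ is the phase in the character formula of \cite{Ma}. By \eqref{howe}, the inverse image of a torus in $Mp(E)$ is abelian.

\begin{lem}\label{linear}
Let $t\in Sp(E)$ be semisimple and preserve a lattice $L$ and an isotropic subspace $V$. Put $E'=V^\perp/V$ and let $L'\subset E'$ be the image of $L\cap V^\perp$. Suppose that $t^\nu=1$ on $E'$ and $L^\perp\subset2\nu L$, for an integer $\nu\ge1$. Let $\HH_{L,V}$ be the space of vectors of $\HH_L$ fixed by $U(L\cap V)$. Then
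$$\tr(\omega(\tilde t)\mid\HH_{L,V})=\Phi(\tilde t)\,D(t,E')^{-1/2}\vol(L'\cap E'^t).$$
\end{lem}

\begin{proof}
Suppose first $V=0$. The trace of $U(e)$ composed with the projector onto $\HH_L$ is $\vol(L)$ if $e\in L^\perp$, and $0$ otherwise. We have
$$U(te)U(-e)=\psi(\tfrac12B(e,te-e))U(te-e).$$
If $e\in E_t$ and $te-e\in L^\perp$, then $\nu e=\sum_{i<\nu}(e-t^ie)\in L^\perp$. Hence $e\in2L$ and the scalar factor is $1$. So the trace of $M_t$ is $D(t,E)^{-1/2}\vol(L)\vol(L^\perp\cap E_t)$. The projection of $L$ to $E_t$ is dual to $L^\perp\cap E_t$, so the product of the two volumes is $\vol(L\cap E^t)$.

In general, choose a $t$-stable decomposition $E=E'\oplus(V\oplus V^*)$ and write $\HH=\HH'\otimes C_c^\infty(V^*)$. Evaluation at $0$ is a map $q:\HH\to\HH'$ which identifies $\HH'$ with the coinvariants of $U(V)$. The operator $M_t$ is the tensor product of the corresponding operators $M'_t$ and $M''_t$. The second is the natural action of $t$ on $C_c^\infty(V^*)$ times a scalar of modulus $1$. For $e=v+v^*$ its integrand is $U(tv)U(tv^*-v^*)U(-v)$. Evaluating at $0$ and integrating over $v$ gives a positive multiple of the Dirac measure at $v^*=0$. So the scalar is $1$, and
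\begin{equation}\label{coinv}
q\circ\omega(\tilde t)=\Phi(\tilde t)M'_t\circ q.
\end{equation}
The group $V$ permutes the terms of \eqref{dec} with stabilizer $L\cap V$, so $q$ is injective on $\HH_{L,V}$. This space is non-zero, because conjugation by $U(L)$ permutes transitively the characters of $(L\cap V)/(L^\perp\cap V)$. Its image is stable under $L'$ and fixed by the image of $L^\perp\cap V^\perp$, which is $L'^\perp$. The image is therefore $\HH'_{L'}$. As $L'^\perp\subset2\nu L'$, the first case applies.
\end{proof}

\section{Representations attached to regular elliptic orbits}\label{s2}

\subsection{}
Let $G$, $(W,\beta)$, $\G$ and $T$ be as in the introduction. Let $A_G$ be the maximal split central torus of $G$ and $Z=k$ the centre of $\Heis(W)$. Write $\fr g=\fr t\oplus\fr m$, where $\fr m$ is $T$-stable, and put $E=\fr m\oplus W$. The Lie algebra of $\G$ is $\fr t\oplus E\oplus k$, and $T$ acts on $E$ through a compact group.

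For $\xi\in\fr t^*$, let $\reg(\xi)$ be the minimum of $|\langle\xi,\alpha^\vee\rangle|$ over the absolute roots $\alpha$; it is $+\infty$ if $G=T$. Suppose $\reg(\xi)>0$. The linear form $f_\xi(Y,e,z)=\xi(Y)+z$ has stabilizer $TZ$. Let $\Omega=\G\cdot f_\xi$, with its Kirillov form.

Let $d_\alpha$ be the integer such that $|\varpi|^2<|\varpi^{2d_\alpha}\langle\xi,\alpha^\vee\rangle|\le1$. Let $r_\xi$ be the automorphism of $E$ which is $\varpi^{d_\alpha}$ on the root space of $\alpha$ and the identity on $W$. It is defined over $k$ and commutes with $T$. We equip $E$ with the form
$$B_\xi(e,e')=f_\xi([r_\xi e,r_\xi e']).$$
These forms stay in a compact set of $T$-invariant symplectic forms. Two forms $B$ and $B(\cdot,A\,\cdot)$ of this set which are close are isometric through $A^{1/2}$, which is close to $1$ and commutes with $T$. We say that a $T$-stable lattice $L\subset E$ is \emph{$\nu$-large} if $L^\perp\subset2\nu L$ for all these forms. Such lattices exist for every $\nu\ge1$.

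Let $\tilde T$ be the double cover of $T$ pulled back from $Mp(E,B_\xi)$. We fix a lattice $\fr u\subset\fr t$ such that $\exp$ converges on $\frac12\fr u$. For $Y\in\fr u$, we lift $\exp Y$ to $\tilde T$ by squaring a lift of $\exp(Y/2)$.

\begin{defi}
A datum is a pair $(\xi,\theta)$, where $\reg(\xi)>0$ and $\theta$ is a genuine character of $\tilde T$ with $\theta(\exp Y)=\psi(\xi(Y))$ for $Y\in\fr u$.
\end{defi}

Then $\tau(t)=\theta(\tilde t)\omega(\tilde t)$ is a representation of $T$ on $\HH$. For a $1$-large lattice $L$ and large $\reg(\xi)$, we put
\begin{equation}\label{rho}
J=\exp(r_\xi L)\,TZ,\qquad \rho(\exp(r_\xi e)tz)=\psi(z)U(e)\tau(t)_{|\HH_L}.
\end{equation}

\subsection{}\label{seq}
Assertions which are to hold for large $\reg(\xi)$ will be proved by contradiction. So we consider a sequence of data $(\xi_n,\theta_n)$ with $\reg(\xi_n)\to\infty$. We pass to subsequences freely, and $n$ is always large.

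We may suppose that the forms $B_{\xi_n}$ converge to a form $B$. Composing $r_{\xi_n}$ with an isometry as above gives a map $r_n$ for which the form is exactly $B$. This changes neither $J$ nor the class of $\rho$. We use on the Lie algebra of $\G$ the coordinates
$$\iota_n(Y,e,z)=(Y,\ r_ne,\ z-\xi_n(Y)).$$
In these coordinates $f_{\xi_n}$ is the form $f(Y,e,z)=z$. The bracket and the exponential map are denoted by $[\,,]_n$ and $\exp_n$. The adjoint actions of $T$ and of $(Y,0,0)$ do not depend on $n$.

\begin{lem}\label{contract}
The brackets $[\,,]_n$ converge to the bracket of $T\ltimes\Heis(E)$,
$$[(Y,e,z),(Y',e',z')]_\infty=(0,\ Ye'-Y'e,\ B(e,e')).$$
\end{lem}

\begin{proof}
The only difference between the brackets is the component of $[e,e']_n$ in $\fr t\oplus E$. We extend scalars and use root vectors. The constants which occur in the brackets $\fr g_\alpha\times\fr g_{-\alpha}\to\fr t$ and $\fr g_\alpha\times W\to W$ are multiplied by $\varpi^{2d_\alpha}$ and $\varpi^{d_\alpha}$. Those of $\fr g_\alpha\times\fr g_{\alpha'}\to\fr g_{\alpha+\alpha'}$ are multiplied by $\varpi^{d_\alpha+d_{\alpha'}-d_{\alpha+\alpha'}}$. The coroot of $\alpha+\alpha'$ is a rational combination of $\alpha^\vee$ and $\alpha'^\vee$, so $d_{\alpha+\alpha'}\le\max(d_\alpha,d_{\alpha'})+O(1)$. All the exponents therefore tend to $+\infty$.
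\end{proof}

Let $L$ be a $1$-large lattice. Let $\fr v\subset\fr u$ be a lattice so small that $\fr vL\subset p^2L$ and that $\omega(\exp\fr v)$ is trivial on $\HH_L$. Put $\fr j=\fr v\oplus L\oplus k$.

\begin{lem}\label{cell}
(i) The map $\exp_n$ is a bijection from $\fr j$ onto an open subgroup $J_n^1$ of $\G$, and the resulting group laws on $\fr j$ converge to that of $T\ltimes\Heis(E)$. The set $J_n$ of \eqref{rho} is the group $TJ_n^1$, and its elements are uniquely written $\exp_n(e)tz$.

(ii) The map $x\mapsto f_{n,x}=\exp_n(x)\cdot f$ identifies $L$ with the open subset $J_n\cdot f$ of $\Omega$. In this chart the Kirillov form converges to $B$, the action of $\exp_n(e)tz$ converges to $x\mapsto e+tx$ uniformly in $e$ and $t$, and
\begin{equation}\label{moment}
f_{n,x}(Y,e,z)\longrightarrow z+B(e,x)+\tfrac12B(Yx,x).
\end{equation}

(iii) Formula \eqref{rho} defines a representation $\rho_n$ of $J_n$, which is irreducible on $J_n^1$. The locally constant function $X\mapsto\rho_n(\exp_nX)$ on $\fr j$ is independent of $n$. It is $1$ on $\fr v$ and $\psi(z)U(e)$ at $(0,e,z)$.
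\end{lem}

\begin{proof}
The image of $\iota_n\fr j$ in $\fr g$ is small, so $\exp_n$ is defined on $\fr j$. By Lemma \ref{contract}, $[\fr j,\fr j]_n\subset p^2\fr j$. The Campbell--Hausdorff series, in which $z$ enters only additively, thus converges on $\fr j$ uniformly in $n$. On any lattice $\fr a$ with $[\fr a,\fr a]\subset p^2\fr a$, this series is congruent to addition modulo $p$. Hence
\begin{equation}\label{second}
\fr a=\fr a_1\oplus\fr a_2\quad\Longrightarrow\quad\exp\fr a=\exp\fr a_1\exp\fr a_2,
\end{equation}
with unique and analytic factorization. This gives (i). Assertion (ii) follows from (i) and Lemma \ref{contract}, because $f_{n,x}=f\circ e^{-\ad_nx}$.

For (iii), write $\exp_n(e)\exp_n(e')=\exp_n(e'')\exp_n(Y,0,z)$. Then $(Y,e'',z)$ tends to $(0,e+e',\frac12B(e,e'))$, uniformly for $e,e'\in L$. Formula \eqref{rho} sends $\exp_n(Y,0,z)$ to $\psi(z)\omega(\exp Y)=\psi(z)$. Since $U$ is locally constant on $\HH_L$, the product is sent to $U(e)U(e')$. Together with $\tau(t)U(e)=U(te)\tau(t)$, this shows that $\rho_n$ is a representation. The same argument, applied to the factorization of $\exp_nX$, gives the last assertions.
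\end{proof}

\subsection{}
\begin{pr}\label{irr}
Let $L$ be $1$-large. If $\reg(\xi)$ is large enough, the representation $\Pi_{\xi,\theta}$ of $\G$ compactly induced from $\rho$ is irreducible. Two given lattices yield the same representation when $\reg(\xi)$ is large enough.
\end{pr}

\begin{proof}
If $L\subset L_1$, then \eqref{dec} shows that $\rho_n(L_1)$ is induced from $\rho_n(L)$. This gives the second assertion. As $\rho_n(L_1)$ is irreducible, it also shows that no element of $J_n(L_1)\smallsetminus J_n(L)$ intertwines $\rho_n(L)$.

Let $g_n\in\G$ intertwine $\rho_n$. By Lemma \ref{cell}, there is a fixed lattice $\fr n\subset\fr t\oplus E$ such that $\rho_n\circ\exp_n$ is the scalar $\psi\circ f$ on $\fr n\oplus k$. Thus $\psi\circ f$ and $\psi\circ(g_nf)$ agree on the intersection of $\fr n\oplus k$ with its conjugate by $g_n$. By duality of lattices, there are bounded sequences of linear forms $f'_n$, $f''_n$, equal to $f$ on $k$, with $g_nf'_n=f''_n$. We may suppose that they converge.

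The maps $x\mapsto(f'_n\circ e^{\ad_nx})_{|E}$ converge to an affine isomorphism from $E$ onto $E^*$. By Lemma \ref{hensel}, $f'_n=\exp_n(x'_n)f_{\xi_n+\zeta'_n}$ with $x'_n\in E$ and $\zeta'_n\in\fr t^*$ bounded. The same holds for $f''_n$. So
$$g'_n=\exp_n(-x''_n)\,g_n\exp_n(x'_n)$$
sends $f_{\xi_n+\zeta'_n}$ to $f_{\xi_n+\zeta''_n}$. Both forms vanish on $W$ and have stabilizer $TZ$. Hence $g'_n\in N_G(T)Z$, and its image $w$ in the Weyl group moves $\xi_n$ by a bounded amount. If $w\ne1$, the image of $w-1$ contains a coroot, which contradicts $\reg(\xi_n)\to\infty$. So $g'_n\in TZ$ and $g_n\in J_n(L_1)$ for a fixed $L_1$. Therefore $g_n\in J_n(L)$.

It follows that $\rho$ occurs once in $\Pi_{\xi,\theta}$. A non-zero subrepresentation contains $\rho$ by Frobenius reciprocity, so it is the whole space.
\end{proof}

By the Stone--von Neumann theorem, $\Pi_{\xi,\theta}=\pi_{\xi,\theta}\otimes\omega_W$. Here $\pi_{\xi,\theta}$ is an irreducible genuine representation of the cover $\tilde G$ pulled back from $Mp(W)$; if $W=0$ it is a representation of $G$. It is supercuspidal, since $J$ is compact modulo $A_GZ$.

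\subsection{}
The next lemma is only used in Section \ref{s5}.

\begin{lem}\label{yu}
Suppose that $W=0$, that $T$ is tame, and that $p$ is odd and prime to the order of the Weyl group. Fix a small lattice $\fr u_0\subset\fr t$. One can choose $L$ arbitrarily large, and then $\fr u\subset\fr u_0$, with the following property. Let $\vartheta$ be a character of $T$ with $\vartheta\circ\exp=\psi\circ\xi$ on $\fr u_0$, where $\reg(\xi)$ is large. Then the regular supercuspidal representation $\pi_{(T,\vartheta)}$ of \cite{Ka} is $\pi_{\xi,\theta}$ for some $\theta$.
\end{lem}

\begin{proof}
Let $E=\bigoplus E_o$ be the decomposition according to the Galois orbits $o$ of pairs $\pm\alpha$. The representation $\pi_{(T,\vartheta)}$ is constructed in \cite{Yu} from twisted Levi subgroups $T=G^0\subset G^1\subset\cdots$ and characters $\phi_i$ of $G^i$ of depth $r_i$. For a root $\alpha$ of $G^{j+1}$ which is not a root of $G^j$, one has $r_j=2d_\alpha+O(1)$.

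By \cite[\S4]{Yu}, the group $K_+$ acts on some non-zero vector by $\prod\hat\phi_i$, where $\hat\phi_i$ agrees with $\phi_i$ on $G^i$ and is trivial on $(G^i,G)_{x,(r_i+,r_i/2+)}$. Let $L_0$ be a fixed small lattice and $e\in L_0\cap E_o$, with $\pm\alpha\in o$. Then $\exp(r_\xi e)$ lies in $K_+$. For $i\le j$ it lies in the group on which $\hat\phi_i$ is trivial, and for $i>j$ it lies in the commutator subgroup of $G^i$. So it fixes the vector, on which $\exp\fr u_0$ acts by $\vartheta$.

Take $L=\bigoplus(L\cap E_o)$ with $L^\perp\subset L_0$, and take $\fr u=\fr v$. Choose any datum $(\xi,\theta)$. By \eqref{second}, the group $J^+=\exp(r_\xi L^\perp)\exp(\fr u)Z$ acts on our vector of $\pi_{(T,\vartheta)}\otimes\psi$ by the same character as on $\rho$. Since $[J^1:J^+]=(\dim\rho)^2$, the only irreducible representation of $J^1$ containing this character is $\rho$. So $\pi_{(T,\vartheta)}\otimes\psi$ contains the twist of $\rho$ by a character of $J/J^1=T/\exp\fr u$. This twist only changes $\theta$, and Proposition \ref{irr} concludes the proof.
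\end{proof}

\section{Momentum map and multiplicities}\label{s3}

\subsection{}
Let $H$ be an algebraic subgroup of $\G$ such that $H\cap A_GZ$ is finite, and let $\chi$ be a smooth character of $H$ of finite order.

Let $\mathcal S$ be the set of subtori of $T$, over $\bar k$, which are $\G(\bar k)$-conjugate to a maximal torus of $H$. It is one orbit of the Weyl group, and it is Galois stable. Let $Y\in\fr t$ be non-zero and tangent to some element of $\mathcal S$. We intersect the elements of $\mathcal S$ to which $Y$ is tangent and the kernels of the weights of $T$ in $E$ which vanish on $Y$. Let $T_Y$ be the identity component of this intersection. It is defined over $k$, and $Y\in\fr t_Y$.

\begin{defi}
The tori $T_Y$, which are finite in number, are the critical tori.
\end{defi}

The following rigidity property is the source of all uniformity in our results.

\begin{lem}\label{rigid}
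Let $Y\in\fr t$ be non-zero, and let $\fr l$ be its centralizer in the Lie algebra of $\G$. Let $H_n$ be conjugates of $H$. Suppose there are $X_n\in\fr h_n\cap\fr l$ whose images in $\fr g$ tend to $Y$. Then $T_Y$ is defined, and $T_Y\subset H_n$ for large $n$.
\end{lem}

\begin{proof}
We work over $\bar k$. Let $\mathcal L$ be the connected centralizer of $Y$. The semisimple part $X_n^s$ is tangent to a maximal torus $S_n$ of $H_n$. For large $n$, $\ad X_n$ is invertible modulo $\fr l$, so $S_n\subset\mathcal L$. Choose $l_n\in\mathcal L$ such that $S'_n=l_nS_nl_n^{-1}$ lies in $T$. Then $S'_n\in\mathcal S$, and $Y_n=\Ad(l_n)X_n^s$ is tangent to $S'_n$.

As $Y$ is central in $\fr l$, the elements $Y_n-Y$ and $X_n-Y$ have the same eigenvalues in a faithful representation of $G$. So $Y_n\to Y$. Since $\mathcal S$ is finite, $Y$ is tangent to $S'_n$ for large $n$, and then $T_Y\subset S'_n$. But $T_Y$ acts trivially on $\fr l$, so it is central in $\mathcal L$. Hence $T_Y\subset S_n$.
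\end{proof}

\subsection{}
Let $(\xi,\theta)$ be a datum. The momentum map $\phi:\Omega\to\fr h^*$ is the restriction of linear forms. Put $M=H\backslash\phi^{-1}(0)$. For $x\in\phi^{-1}(0)$, the tangent space $\fr h\cdot x$ is isotropic, and the stabilizer $H_x$ acts on the symplectic space
$$N_x=(\fr h\cdot x)^\perp/\fr h\cdot x.$$
Write $x=g\cdot f_\xi$. Then $g^{-1}H_xg$ is an algebraic subgroup of $TZ$ which meets $A_GZ$ in a finite group. So it is a compact subgroup of $T$. For $h=gtg^{-1}\in H_x$ we put
$$\kappa(h,x)=\chi(h)^{-1}\,\theta(\tilde t)\Phi(\tilde t)\,D(h,N_x)^{-1/2}.$$
With the Haar measure of mass $1$ on $H_x$, we define
\begin{equation}\label{weight}
\mathsf w(x)=\int_{\{h\in H_x\,:\,N_x^h=N_x^{H_x}\}}\kappa(h,x)\,dh.
\end{equation}
If $H_x$ acts trivially on $N_x$, then \eqref{coinv} shows that $\kappa(\cdot,x)$ is a character of $H_x$. In this case $\mathsf w(x)$ is $1$ if this character is trivial, and $0$ otherwise.

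Let $M_d\subset M$ be the set of classes of those $x$ with $\dim N_x^{H_x}=2d$. Under the hypotheses below, we shall see that $M$ is locally the quotient of a symplectic ball by a finite group. So $M_d$ is a symplectic manifold of dimension $2d$. We write $\int_M$ for the sum of the integrals over the $M_d$.

Let $\nu\ge1$ be an integer which kills the torsion of $(T/S)(k)$ whenever $S$ is critical or trivial. We fix a $\nu^2$-large lattice $L$, which defines $\Pi_{\xi,\theta}$, and a norm on $\fr t$.

\begin{theo}\label{main}
There is a constant $C>0$ with the following property. Let $(\xi,\theta)$ be a datum such that

(a) $\reg(\xi)\ge C$,

(b) for every critical torus $S$, either $\|\xi_{|\fr s}\|\ge C$ or $\xi_{|\fr s}=0$,

(c) for every $x\in\phi^{-1}(0)$, the Lie algebra $\fr h_x$ acts trivially on $N_x$.

\noindent Then $M$ is a disjoint union of compact open subsets, over each of which the integral of $\mathsf w$ is a natural number. Summing these numbers, we have in $\mathbb N\cup\{\infty\}$
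$$\dim\Hom_H(\Pi_{\xi,\theta},\chi)=\int_M\mathsf w.$$
If the first alternative of (b) holds for all $S$, then the stabilizers $H_x$ are finite and (c) is automatic.
\end{theo}

The last assertion follows from Lemma \ref{rigid}, applied to a constant sequence. Indeed, if $g^{-1}H_xg$ had a non-zero tangent vector $Y$, then $g^{-1}Hg$ would contain $T_Y$, and $\xi$ would vanish on $\fr t_Y$. The rest of the section proves the formula.

\subsection{}
The cells $gJ\cdot f_\xi$, $g\in\G/J$, form a partition of $\Omega$. So $M$ is a disjoint union of compact open sets indexed by $H\backslash\G/J$. By Mackey's formula, $\Hom_H(\Pi_{\xi,\theta},\chi)$ is a product indexed by the same set. It therefore suffices to prove, for all conjugates of $(H,\chi)$ at once, that
\begin{equation}\label{local}
\dim\Hom_{H\cap J}(\rho,\chi)=\int_{(H\cap J)\backslash(\phi^{-1}(0)\cap J\cdot f_\xi)}\mathsf w.
\end{equation}

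If no constant $C$ works, there are counterexamples $(\xi_n,\theta_n,H_n,\chi_n)$ satisfying (a), (b) and (c) with $C=n$. We use the conventions and coordinates of paragraph \ref{seq}. We may suppose that $\fr h_n$ converges in the Grassmannian to a subalgebra $\fr h_\infty$ for $[\,,]_\infty$. On any fixed lattice of $E$, the zero level is
$$\Sigma_n=\{x\mid f_{n,x}(\fr h_n)=0\}.$$
Put $K_n=H_n\cap J_n$ and $K_n^1=H_n\cap J_n^1$. These groups are compact, since $H_n\to\G/A_GZ$ is proper. As $H_n$ is algebraic, $K_n^1=\exp_n(\fr h_n\cap\fr j)$. We take $\fr v$ so small that $\exp_n$ is defined on $m^{-1}\fr j$, where $m$ is the order of $\chi$. Then $\chi_n$ is trivial on $K_n^1$.

Suppose that $\fr h_\infty$ contains $k$. Choose $X_n\in\fr h_n$ tending to $(0,0,z)$, with $\psi(z)\ne1$. Then $\rho_n(\exp_nX_n)=\psi(z)$, and $f_{n,x}(X_n)\ne0$ for all $x\in L$. Both sides of \eqref{local} are zero.

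So we may suppose $\fr h_\infty\cap k=0$. Then $\fr h_\infty\cap(E\oplus k)$ is the graph $\fr q$ of a linear form $v\mapsto z(v)$ on a subspace $V\subset E$. This subspace is isotropic, because $[\fr q,\fr q]_\infty\subset k$. We choose subspaces $\fr q_n\subset\fr h_n$ tending to $\fr q$. Let $\fr s$ be the projection of $\fr h_\infty$ to $\fr t$; it preserves $V$. Finally let
$$\Sigma=\{x\in E\mid z(v)+B(v,x)=0\text{ for all }v\in V\},$$
an affine subspace with direction $V^\perp$.

\subsection{}
\begin{lem}\label{toral}
If $\fr s\ne0$, then $\fr s$ is the Lie algebra of a critical torus $S$, and $\xi_n$ vanishes on $\fr s$. Moreover, there is a convergent sequence $u_n\in E$ such that $\fr s\subset e^{-\ad_nu_n}\fr h_n$.
\end{lem}

\begin{proof}
Let $Y\in\fr s$ be non-zero, and let $X_n\in\fr h_n$ tend to $(Y,e,z)$. Consider the component of $e^{-\ad_nu}X_n$ in $YE$, as a function of $u\in YE$. It converges to an affine isomorphism with linear part $Y$. By Lemma \ref{hensel} it has a zero $u_n$, and $u_n$ converges to some $u$.

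The element $e^{-\ad_nu_n}X_n$ commutes with $Y$. Its image in $\fr g$ tends to $Y$, since $r_n\to0$ on $\fr m$. By Lemma \ref{rigid}, $e^{-\ad_nu_n}\fr h_n$ contains $\fr t_Y$. In our coordinates, this means that it contains $(Y',0,\xi_n(Y'))$ for all $Y'\in\fr t_Y$.

The limit $e^{-\ad_\infty u}\fr h_\infty$ does not contain $k$. So $\xi_n$ is bounded on $\fr t_Y$, and by (b) it vanishes there. Passing to the limit, $\fr t_Y\subset\fr s$. Thus $\fr s$ is the union of finitely many subspaces $\fr t_Y$, and it equals one of them.
\end{proof}

If $\fr s=0$ we put $S=1$.

\begin{lem}\label{level}
The torus $S$ acts trivially on $V^\perp/V$. For every lattice $\Lambda\subset E$, the set $\Sigma_n\cap\Lambda$ is the image of $\Sigma\cap\Lambda$ under an analytic embedding $\sigma_n$ which tends to the inclusion.
\end{lem}

\begin{proof}
By \eqref{moment} and Lemma \ref{hensel}, the set defined by $f_{n,x}(\fr q_n)=0$ has the stated form. Inside it, $\Sigma_n$ is defined by analytic equations. So for the second assertion it is enough to find, in some fixed lattice, a non-empty submanifold of $\Sigma_n$ of dimension $\dim V^\perp$.

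Conjugation by $\exp_n(u_n)$ changes neither $V$ nor this problem. So we may suppose $\fr s\subset\fr h_n$. Then $\fr h_\infty=\fr s\oplus\fr q$. Decomposing under $\fr s$, we can write
$$\fr h_n=\fr s\oplus\fr q'_n\oplus\fr q''_n,$$
where $\fr q'_n$ is centralized by $\fr s$ and tends to the graph over $V^{\fr s}$, and $\fr q''_n=\fr h_n\cap\fr sE$ tends to $\fr sV$.

For $x\in E^{\fr s}$, the form $f_{n,x}$ vanishes on $\fr s$. It is $\fr s$-invariant, so it also vanishes on $\fr q''_n$. The space $E^{\fr s}$ is symplectic, so Lemma \ref{hensel} applies to the remaining equations $f_{n,x}(\fr q'_n)=0$. Thus, in a large fixed lattice, $\Sigma_n\cap E^{\fr s}$ is a non-empty manifold of dimension $\dim E^{\fr s}-\dim V^{\fr s}$.

Let $x$ be one of its points. The algebra $\fr h_{n,x}$ is abelian and contains $\fr s$. Hence $\fr sN_x$ has dimension $\dim\fr sE-2\dim\fr q''_n$. By (c), we get $\dim\fr sE=2\dim\fr sV$, which is the first assertion. Moreover $\fr q''_n$ maps injectively to the tangent space at $x$, and its image meets the tangent space of $E^{\fr s}$ in $0$. Moving $\Sigma_n\cap E^{\fr s}$ by small elements of $\exp_n\fr q''_n$ gives a submanifold of $\Sigma_n$ of dimension
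$$\dim E^{\fr s}-\dim V^{\fr s}+\dim\fr sV=\dim E-\dim V.$$
This proves the lemma.
\end{proof}

\subsection{}
If the right side of \eqref{local} is non-zero, then $\Sigma$ meets $L$ by Lemma \ref{level}. The same holds if the left side is non-zero. Indeed, by Lemma \ref{cell}, $\rho_n(K_n^1)$ contains $\psi(z(v))U(v)$ for $v\in L\cap V$. So $\psi\circ z$ is trivial on $L^\perp\cap V$, which means that $z=-B(\cdot,x)$ on $V$ for some $x\in L$.

We may therefore suppose that $\Sigma_n\cap L$ is not empty. After conjugating $H_n$ by an element of $J_n$ and repeating the above, we may suppose $0\in\Sigma_n$. Then $z=0$ and $\Sigma=V^\perp$. By Lemma \ref{level}, the right side of \eqref{moment} vanishes on $\fr h_\infty\times V^\perp$. Its linear term shows that
$$\fr h_\infty=\fr s\oplus V.$$
Let $E'$ and $L'$ be as in Lemma \ref{linear}. By Lemma \ref{cell}, the space of $K_n^1$-fixed vectors of $\rho_n$ is $\HH_{L,V}$.

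For $x\in\Sigma_n\cap L$, we identify the tangent space of $\Omega$ at $x$ with $(E,B)$ by means of $\exp_n(x)$. Then $\fr h_n\cdot x$ becomes the projection $V_x$ of $e^{-\ad_nx}\fr h_n$ to $E$. It is orthogonal to the tangent space of $\Sigma_n$, so $\dim V_x\le\dim V$. It contains the image of $\fr q_n$, which tends to $V$. So $V_x$ equals this image and tends to $V$ uniformly in $x$, and the tangent space of $\Sigma_n$ is $V_x^\perp$.

It follows that $\fr h_{n,x}$ has the dimension of $\fr s$ and is uniformly close to $\{(Y,-Yx,0)\mid Y\in\fr s\}$. As $\fr vL\subset L$, we get
\begin{equation}\label{split}
\fr h_n\cap\fr j=(\fr q_n\cap\fr j)\oplus(\fr h_{n,x}\cap\fr j).
\end{equation}

The group $F=K_n/K_n^1$ is a finite subgroup of $T/\exp\fr v$. There are finitely many such subgroups, so we may suppose that $F$ does not depend on $n$. For each $\gamma\in F$ we choose representatives $a_n=\exp_n(e_n)t_nz_n\in K_n$ such that $(e_n,t_n)$ converges to some $(e_\gamma,t_\gamma)$.

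\begin{lem}\label{chart}
The quotient $K_n^1\backslash(\Sigma_n\cap L)$ can be identified with $L'$ in such a way that

(i) the quotient map, composed with $\sigma_n$, tends to the projection $L\cap V^\perp\to L'$, and the reduced symplectic form tends to that of $E'$,

(ii) each $\gamma\in F$ acts by the affine map induced by $x\mapsto e_\gamma+t_\gamma x$.

\noindent Moreover $\gamma^\nu$ acts trivially.
\end{lem}

\begin{proof}
Choose a splitting $L\cap V^\perp=(L\cap V)\oplus L'$, and linear isomorphisms $i_n:V\to\fr q_n$ tending to the inclusion. The map
$$(v,y)\longmapsto\exp_n(i_nv)\cdot\sigma_n(y)$$
tends to $(v,y)\mapsto v+y$. So it is an isomorphism from $(L\cap V)\times L'$ onto $\Sigma_n\cap L$. By \eqref{second} and \eqref{split}, the $K_n^1$-orbits are the sets on which $y$ is constant. This gives an identification satisfying (i).

An element $\gamma$ then acts on $L'$ by an analytic map $\gamma_n$. The limit $x\mapsto e_\gamma+t_\gamma x$ of the action of $a_n$ preserves $V^\perp$, so $t_\gamma$ preserves $V$. Hence $\gamma_n$ tends to the induced affine map $\gamma_\infty$, and the $\gamma_\infty$ form an action of $F$. The average
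$$g_n=\frac1{|F|}\sum_{\gamma\in F}\gamma_\infty^{-1}\gamma_n$$
tends to the identity, so it is an automorphism of $L'$. It satisfies $g_n\gamma_n=\gamma_\infty g_n$. Composing our identification with $g_n$ gives (ii) and preserves (i).

Finally, $a_n^{|F|}\in K_n^1$, so $t_\gamma^{|F|}\in\exp(\fr s\cap\fr v)\subset S$. By the choice of $\nu$, $t_\gamma^\nu\in S$, and $S$ acts trivially on $E'$. Thus $\gamma_\infty^\nu$ is a translation of finite order, hence the identity.
\end{proof}

This lemma provides the orbifold charts announced before Theorem \ref{main}.

\subsection{}
Let $L'^\gamma$ be the set of fixed points of $\gamma$ in $L'$, with the Liouville measure of the reduced form. If $x\in\Sigma_n\cap L$ lies above a point of $L'^\gamma$, then $\gamma$ has a representative in $H_{n,x}$. For any representative $a$ of $\gamma$, put
$$\Xi(\gamma)=\chi_n(a)^{-1}\tr(\rho_n(a)\mid\HH_{L,V}).$$
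This does not depend on $a$.

\begin{lem}\label{trace}
If $L'^\gamma$ is empty, then $\Xi(\gamma)=0$. Otherwise,
$$\Xi(\gamma)=\kappa(a,x)\vol(L'^\gamma)$$
for every $x$ above $L'^\gamma$ and every representative $a\in H_{n,x}$ of $\gamma$.
\end{lem}

\begin{proof}
Let $(a,x)$ be as in the second assertion, and write $a=\exp_n(x)t\exp_n(-x)$ with $t\in T$. Then $\rho_n(a)=U(x)\tau(t)U(-x)$. Since $x$ is close to $L\cap V^\perp$, the operator $U(x)$ preserves $\HH_{L,V}$. Since $V_x$ is close to $V$, we have $\HH_{L,V}=\HH_{L,V_x}$.

The element $t$ preserves the isotropic space $V_x$, and $V_x^\perp/V_x=N_x$. The differential of the quotient map identifies the action of $t$ on $N_x$ with the linear part of $\gamma$. In particular $t^\nu=1$ on $N_x$. Let $L'_x\subset N_x$ be the image of $L\cap V_x^\perp$. Lemma \ref{linear} gives
$$\Xi(\gamma)=\kappa(a,x)\vol(L'_x\cap N_x^a).$$
By Lemma \ref{chart}, the same differential sends $L'_x\cap N_x^a$ onto the lattice of which $L'^\gamma$ is a translate. The reduced forms converge, so for large $n$ their Liouville density on $L'^\gamma$ is constant. The two volumes are therefore equal.

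Now suppose $\Xi(\gamma)\ne0$; we shall find a fixed point. As $L$ is $\nu^2$-large, $\nu L$ is $1$-large, and
$$\HH_L=\bigoplus_{x\in L/\nu L}U(x)\HH_{\nu L}.$$
The terms on which $U(V\cap(\nu L)^\perp)$ is trivial are those with $x\in L\cap V^\perp$ modulo $\nu L$. Their sum contains $\HH_{L,V}$. So the trace of $\rho_n(a_n)$ on $\HH_{L,V}$ is the average, over $v\in L\cap V$, of the traces of $\rho_n(a_n)U(v)$ on this sum.

Such an operator permutes the terms by $x\mapsto e_\gamma+t_\gamma(x+v)$. One of these permutations must have a fixed point. So there is $y\in L'$ with $\gamma y-y\in\nu L'$. Then $\gamma^iy-y\in\nu L'$ for all $i$. The barycentre $\nu^{-1}\sum_{i<\nu}\gamma^iy$ thus lies in $L'$, and it is fixed by $\gamma$.
\end{proof}

We can now finish the proof of Theorem \ref{main}. By Lemma \ref{trace}, $\kappa(a,x)$ depends only on $\gamma$; we write it $\kappa(\gamma)$. Then
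$$\dim\Hom_{K_n}(\rho_n,\chi_n)=\frac1{|F|}\sum_{\gamma\in F}\Xi(\gamma)=\frac1{|F|}\sum_{\gamma\in F}\int_{L'^\gamma}\kappa(\gamma).$$
Let $y\in L'$ be the image of $x$. Its stabilizer $F_y$ is the image of $H_{n,x}$. Outside finitely many proper affine subspaces of $L'^\gamma$, one has $N_x^\gamma=N_x^{F_y}$. Let $L'_d$ be the set of $y$ with $\dim N_x^{F_y}=2d$. Exchanging the sum and the integral, and using \eqref{weight}, the right side becomes
$$\sum_d\int_{L'_d}\frac{|F_y|}{|F|}\,\mathsf w(x)\,dy.$$
The map from $L'_d$ to $M_d$ is a local symplectic isomorphism, and its fibre through $y$ has $|F|/|F_y|$ elements. This proves \eqref{local} for large $n$, a contradiction. \qed

\section{The metaplectic representation and symmetric subgroups}\label{s4}

In this section $(\xi,\theta)$ satisfies (a) and (b) of Theorem \ref{main}.

\begin{co}\label{free}
Suppose that $H$ acts freely on $\phi^{-1}(0)$. Then
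$$\dim\Hom_H(\Pi_{\xi,\theta},\chi)=\vol(M).$$
This number is non-zero exactly when $M$ is not empty, and finite exactly when $M$ is compact.
\end{co}

\begin{proof}
Here $\mathsf w=1$, and each non-empty piece of $M$ in Theorem \ref{main} has volume at least $1$.
\end{proof}

Let $\phi_W:W\to\fr g^*$ be given by $\langle\phi_W(w),X\rangle=-\frac12\beta(Xw,w)$, as in \cite{MT}. We extend $\xi$ to $\fr g$ by $0$ on $\fr m$.

\begin{co}\label{weil}
Suppose $A_G=1$, take $H=G$ and $\chi=1$, and suppose that $\xi$ vanishes on the Lie algebra of no critical torus. Then
$$\dim\Hom_{\tilde G}(\omega_W,\pi_{\xi,\theta}^\vee)=\int_{T\backslash\phi_W^{-1}(\xi)}\mathsf w.$$
\end{co}

\begin{proof}
The left side is $\dim\Hom_G(\Pi_{\xi,\theta},\mathbb C)$. On $\Omega=G\cdot\xi\times W$ the momentum map is $(\eta,w)\mapsto\eta-\phi_W(w)$. So $M=T\backslash\phi_W^{-1}(\xi)$.
\end{proof}

Here the critical tori are identity components of intersections of kernels of roots and of weights of $W$. For instance, let $G=T$ be a non-trivial subtorus of a maximal irreducible torus of $Sp(W)$, as in \cite[Section 5]{MT}. Then $W$ is a field on which $T$ acts by multiplication. The only critical torus is $T$, and the action on $W\smallsetminus\{0\}$ is free. So the multiplicity of $\theta^{-1}$ in $\omega_W$ is $\vol(T\backslash\phi_W^{-1}(\xi))$ for all but finitely many $\theta$, whatever the ramification.

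\begin{co}
Suppose that $N_x=0$ for all $x\in\phi^{-1}(0)$. Then $\dim\Hom_H(\Pi_{\xi,\theta},\chi)$ is the number of orbits $H\cdot x\subset\phi^{-1}(0)$ for which the character $\kappa(\cdot,x)$ is trivial. The hypothesis holds if $W=0$ and $H$ is a symmetric subgroup of $G$.
\end{co}

\begin{proof}
The first assertion is Theorem \ref{main}. For the second, let $\fr g=\fr h\oplus\fr p$ be the eigenspace decomposition of the involution. If $x$ vanishes on $\fr h$, then $\fr h\cdot x$ and $\fr p\cdot x$ are both isotropic, so they are Lagrangian.
\end{proof}

For sufficiently regular $\xi$, this gives a formula of the type of \cite{HM} which allows wild tori and $p=2$.

\section{Root numbers and geometry of the momentum map}\label{s5}

\subsection{}
We consider the adjoint forms of Models 6--10 of \cite{WZ1}. The group $G$ is split over $\mathbb Q$, and $\rho_X$ is a minuscule symplectic representation of its dual group:
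\begin{center}
\begin{tabular}{c|c|c}
$G$&$\rho_X$&principal $SL_2$\\ \hline
$PGSp_{10}$&spin&$16+10+6$\\
$PGSp_6\times PGL_2$&spin $\otimes$ standard&$8+6+2$\\
$PGSO_8\times PGL_2$&half-spin $\otimes$ standard&$8+6+2$\\
$PGSO_{12}$&half-spin&$16+10+6$\\
$E_7$&$56$&$28+18+10$
\end{tabular}
\end{center}
The last column gives the restriction of $\rho_X$ to the principal $SL_2$. The subgroup is $H=PGL_2\ltimes U_H$. Here $U_H$ is the unipotent radical of a parabolic subgroup whose Levi factor has type $A_1^3$, with simple roots $\alpha_1,\alpha_2,\alpha_3$, and $PGL_2$ is diagonal in this factor. The model is defined by a character $\psi\circ\ell$, where $\ell:H\to\mathbb G_a$ is a homomorphism.

We use the following facts from \cite{WZ1}. There is a Borel subgroup $B_0$, with torus $T_0$, such that $B_0\cap H=1$ and $\fr b_0\oplus\fr h=\fr g$. For a simple root $\alpha$, let $H_\alpha$ be the intersection of $H$ with the parabolic subgroup $P_\alpha\supset B_0$ of semisimple rank one.

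(U) If $\alpha$ is not one of the $\alpha_i$, then $H_\alpha$ is the root subgroup of $-\alpha$, and $\ell$ is non-zero on it.

(T) If $\alpha=\alpha_i$, then $H_\alpha$ is a split maximal torus of $PGL_2$. In the Levi quotient of $P_\alpha$ it is conjugate to the image of the cocharacter $\lambda_\alpha=\frac12(\alpha_i^\vee+\alpha_j^\vee-\alpha_l^\vee)$, where $\{i,j,l\}=\{1,2,3\}$. This cocharacter is a weight of $\rho_X$.

Let $\WW$ be the Weyl group and $\Theta\subset X_*(T_0)$ the set of weights of $\rho_X$. It is the orbit of $\lambda_{\alpha_1}$, so no weight is proportional to a coroot. Let $\Theta^+$ be the set of weights of positive height. By the table there are three weights of height $\frac12$, and these are the ones in (T). Hence the elements of $\Theta^+$ made negative by a simple reflection $s_\alpha$ are $\lambda_\alpha$ and $-s_\alpha\lambda_\alpha$ in case (T), and there are none in case (U). In particular each simple root takes the value $2$ or $0$ on the sum of $\Theta^+$. As $G$ is adjoint,
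\begin{equation}\label{even}
\sum_{\lambda\in\Theta^+}\lambda\in2X_*(T_0).
\end{equation}

\subsection{}
For $\xi\in\fr t_0^*$ put $a_\lambda=\langle\xi,\lambda\rangle$. Let $\eta(\xi)\in\fr g^*$ be the form equal to $\xi$ on $\fr b_0$ and to $d\ell$ on $\fr h$. The next proof is a reduction to rank one in the manner of Knop \cite{Kn} and Sakellaridis \cite{Sa}.

\begin{lem}\label{torsor}
(i) On the open set where all $a_\lambda$, $\lambda\in\Theta$, are non-zero, there are morphisms $h_w$ to $H$, for $w\in\WW$, such that
$$\eta(w\xi)=h_w(\xi)\eta(\xi),\qquad h_{ww'}(\xi)=h_w(w'\xi)h_{w'}(\xi).$$
In case (U), $h_{s_\alpha}(\xi)\in U_H$. In case (T), $h_{s_\alpha}(\xi)$ is the image of $a_{\lambda_\alpha}/a_{s_\alpha\lambda_\alpha}$ under an isomorphism $\mathbb G_m\simeq H_\alpha$. If a reflection $s$ fixes $\xi$, then $h_s(\xi)=1$.

(ii) For $\xi$ outside finitely many rational hyperplanes, the geometric conjugates of $\xi$ which restrict to $d\ell$ on $\fr h$ form one free $H$-orbit, that of $\eta(\xi)$.
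\end{lem}

\begin{proof}
If $\xi$ is regular, the stabilizer of $\eta(\xi)$ in $G$ is a torus of $B_0$, so it meets $H$ trivially. Thus the $h_w$ are unique, and it suffices to construct them for simple reflections.

The restriction of $\eta(\xi)$ to $\fr p_\alpha$ factors through the Levi quotient. Its semisimple component is a matrix $\left(\begin{smallmatrix}d&x\\y&-d\end{smallmatrix}\right)$ with eigenvalues $\pm a/2$, where $a=\langle\xi,\alpha^\vee\rangle$. One eigenline corresponds to $B_0$. An element of $H_\alpha$ which moves the other eigenline to this one sends $\eta(\xi)$ to $\eta(s_\alpha\xi)$.

In case (U), make $H_\alpha$ upper triangular. Then $y$ is a non-zero constant, and the eigenlines $(d\pm a/2:y)$ differ by a translation by $a/y$. In case (T), make $H_\alpha$ diagonal. The vanishing of $\eta(\xi)$ on $\fr h_\alpha$ says that $d=a/2-a_{\lambda_\alpha}$. The eigenlines $(x:\pm a/2-d)$ are then $(x:a_{\lambda_\alpha})$ and $(x:a_{s_\alpha\lambda_\alpha})$. This gives the formulas. In both cases $h_{s_\alpha}(\xi)=1$ when $a=0$, and the cocycle relation extends this to all reflections.

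For (ii), let $\mathcal Y$ be the variety of pairs $(\eta,B')$, where $\eta$ is regular semisimple, restricts to $d\ell$ on $\fr h$, and vanishes on the nilradical of the Borel subalgebra $\fr b'$. Such a pair determines $\xi=\eta_{|\fr b'}\in\fr t_0^*$. The variety $\mathcal Y$ is a $\WW$-torsor over an open subset of an affine space. The open part where $B'\in H\cdot B_0$ is irreducible, of dimension $\dim H+\dim T_0$. By (i) its closure is $\WW$-stable, so $\mathcal Y$ is irreducible.

Let $(\eta,B')\in\mathcal Y$, with $B'$ in one of the finitely many other $H$-orbits. Then $\xi=d\ell$ on $\fr b'\cap\fr h$. If $B'\cap H$ contains a non-trivial torus, this puts $\xi$ in a rational hyperplane depending only on the orbit. Otherwise $d\ell$ vanishes on $\fr b'\cap\fr h$ and there is no condition on $\xi$. The orbit then contributes a subvariety of $\mathcal Y$ of dimension $\dim H\cdot B'+\dim(\fr b'\cap\fr h)+\dim T_0=\dim\mathcal Y$, which is impossible.
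\end{proof}

\subsection{}
Let $\fr c=\fr t_0^*/\WW$, an affine space. Let $\fr c^\circ$ be the complement of the images of the root hyperplanes, the hyperplanes $a_\lambda=0$, and those of Lemma \ref{torsor}. Let $K$ be a $p$-adic field or $\mathbb C$, and $c\in\fr c^\circ(K)$. The orbit in Lemma \ref{torsor} (ii) is an $H$-torsor $\mathcal Z_c$ over $K$. Its class is that of a quaternion algebra. We put $\inv_K(c)=1$ if it is trivial, and $-1$ otherwise.

Choose $\xi\in\fr t_0^*(\bar K)$ above $c$, and define $u:\Gal(\bar K/K)\to\WW$ by $\sigma(\xi)=u(\sigma)^{-1}\xi$. The class of $\mathcal Z_c$ is that of the cocycle
\begin{equation}\label{cocycle}
\sigma\longmapsto h_{u(\sigma)^{-1}}(\xi)^{-1}.
\end{equation}
Over a local or global field, $u$ lifts to a homomorphism $\varphi$ from the Weil group to the normalizer of the dual torus \cite[(2.6)]{LS}. Let $K_\lambda$ be the field of definition of $\lambda\in\Theta$ for the action $u$; it contains $a_\lambda$. Its Weil group acts on the line of weight $\lambda$ by a character $\chi_\lambda$ of $K_\lambda^\times$. Then $\rho_X\circ\varphi$ is the sum of the $\Ind\chi_\lambda$ over the Galois orbits in $\Theta$.

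We call $\lambda$ symmetric if $-\lambda$ is in its orbit. In that case $K_\lambda$ is quadratic over the field of definition $K_{\pm\lambda}$ of the pair $\pm\lambda$, and $a_\lambda$ has trace $0$. Since $\rho_X$ is symplectic, $\chi_\lambda$ restricts on $K_{\pm\lambda}^\times$ to the quadratic character of this extension.

Let $\mathbb C[\Theta]$ be the permutation representation. We define
$$e_K(c)=\varepsilon(\tfrac12,\mathbb C[\Theta],\psi)\prod_{\lambda\in\Theta/\Gal}\chi_\lambda(a_\lambda)^{-1}.$$

\begin{lem}
The number $e_K(c)$ depends neither on $\psi$ nor on $\varphi$.
\end{lem}

\begin{proof}
For a root $\alpha$, let $\Theta_\alpha$ be the set of $\lambda\in\Theta$ with $\langle\alpha,\lambda\rangle=1$. The involution $-s_\alpha$ of $\Theta_\alpha$ has no fixed point, so $|\Theta_\alpha|$ is even. Hence $s_\alpha$ is an even permutation of $\Theta$. Thus $\det\mathbb C[\Theta]=1$, and $\psi$ does not matter.

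Another lift differs from $\varphi$ by the parameter of a character $\vartheta$ of the torus obtained by twisting $T_0$ by $u$. This multiplies $\chi_\lambda$ by $\vartheta\circ N_{K_\lambda/K}\circ\lambda$. So it divides $e_K(c)$ by the value of $\vartheta$ at
$$\prod_{\lambda\in\Theta}\lambda(a_\lambda)=\prod_{\lambda\in\Theta^+}\lambda(-1),$$
which is $1$ by \eqref{even}.
\end{proof}

\begin{pr}\label{signs}
One has $e_K(c)=\inv_K(c)$.
\end{pr}

\begin{proof}
Both sides are locally constant in $c$, and equal to $1$ if $u$ is trivial. We treat two more cases, with $\psi$ of conductor $\mathcal O_K$, and then use a product formula.

\emph{First case: $u$ is unramified.} Take $\varphi$ unramified, and let $v$ be the valuation. The $\varepsilon$-factor is $1$, and two opposite orbits contribute $\chi_\lambda(-1)=1$. So $e_K(c)=\prod(-1)^{v(a_\lambda)}$, over the symmetric orbits.

On the other side, $\inv_K(c)=(-1)^{v(\det h_w(\xi))}$, where $w^{-1}$ is the image of Frobenius and the determinant is taken in $PGL_2$. By Lemma \ref{torsor} and induction on the length, $v(\det h_w(\xi))$ has the parity of $\sum v(a_\lambda)$. This sum is over the pairs $\pm\lambda$ such that $\lambda$ and $w\lambda$ have heights of opposite signs. Along a cycle of $w$ on the pairs, $v(a_\lambda)$ is constant, and the number of sign changes is odd exactly when the orbit is symmetric. The two sides agree.

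\emph{Second case: the residue characteristic is large, $\xi$ is integral, all $a_\lambda$ are units, and inertia maps onto $\{1,s_\alpha\}$.} The cocycle \eqref{cocycle} has integral values. By Lemma \ref{torsor}, its reduction is trivial on inertia. It factors through a group of order prime to the residue characteristic, so the theorems of Lang and Hensel give $\inv_K(c)=1$.

The map $u$ is the product of the character $\sgn'$ of a ramified quadratic extension $K'$, with values in $\{1,s_\alpha\}$, and of an unramified map sending Frobenius to an element $w$ which fixes $\alpha$. Let $\mu$ be a tame character of $K'^\times$ extending $\sgn'$. We take $\varphi=\varphi_1\varphi_2$, where $\varphi_1=\Ind\mu$ has values in the root $SL_2$ of $\alpha$, and $\varphi_2$ is unramified and centralizes this $SL_2$. If $\langle\alpha,\lambda\rangle=0$, then $\chi_\lambda$ is unramified. If $\lambda\in\Theta_\alpha$, then $\chi_\lambda=\mu\circ N_{K_\lambda/K'}$ on units. So the product of the $\chi_\lambda(a_\lambda)$ is the quadratic residue symbol of $\prod_{\lambda\in\Theta_\alpha}\bar a_\lambda$.

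Write $|\Theta_\alpha|=2r$. In the residue field $\bar a_{-s_\alpha\lambda}=-\bar a_\lambda$. So the last product is $(-1)^rb^2$, where $b$ is the product over representatives of the $r$ pairs. Frobenius multiplies $b$ by the signature $\sgn(w)$ of $w$ on $\Theta_\alpha$. The residue symbol is therefore $\sgn'(-1)^r\sgn(w)$.

The ramified part of $\mathbb C[\Theta]$ is $\sgn'\otimes\mathbb C[\Theta_\alpha]$, with $\mathbb C[\Theta_\alpha]$ unramified. Its $\varepsilon$-factor is $\varepsilon(\frac12,\sgn',\psi)^{2r}\sgn(w)=\sgn'(-1)^r\sgn(w)$. Hence $e_K(c)=1$.

\emph{General case.} Let $\dot K$ be a totally imaginary number field with a completion $\dot K_{v_0}=K$. For $\dot c\in\fr c^\circ(\dot K)$, the product of the local signs $\inv(\dot c)$ is $1$. So is the product of the local numbers $e(\dot c)$. Indeed, for a global $\varphi$ the $\chi_\lambda$ are Hecke characters, and Dedekind zeta functions have root number $1$.

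Let $\fr d\subset\fr c$ be the image of the points which lie on a root hyperplane and on a second root or weight hyperplane. It has codimension at least $2$. The complement of such a subset in an affine space satisfies strong approximation away from one place \cite[Lemma 1.1]{We}. Fix a large finite set of finite places containing $v_0$. We can then choose $\dot c$ close to $c$ at $v_0$, close to a point with trivial $u$ at the other places of this set, and integral with reduction outside $\fr d$ at all remaining finite places.

At such a remaining place, inertia fixes the reduction of $\xi$, whose stabilizer is generated by reflections. So we are in the first or the second case. The two sides thus agree at every place other than $v_0$, and therefore at $v_0$.
\end{proof}

\subsection{}
Suppose that $p$ does not divide $|\WW|$. Let $T$ be an elliptic maximal torus of $G$ over $k$, and fix a small lattice $\fr u_0\subset\fr t$. Let $\vartheta$ be a character of $T$, and choose $\xi\in\fr t^*$ with $\vartheta\circ\exp=\psi\circ\xi$ on $\fr u_0$.

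When $\reg(\xi)$ is large, Kaletha \cite[Section 5]{Ka} attaches to $(T,\vartheta)$ and tame $\chi$-data a parameter $\varphi$ and a packet $\Pi_\varphi(G)$. The parameter lifts $u$ and agrees on wild inertia with the parameter of $\vartheta$. The members of the packet are the $\pi_{(jT,\vartheta_j)}$. Here $j$ runs over the rational classes of embeddings stably conjugate to $T\subset G$, and $\vartheta_j\circ j$ is $\vartheta$ times a tame character.

\begin{theo}\label{eps}
There are finitely many proper subspaces of $\fr t^*$ and a constant $C$ such that, if $\xi$ is at distance at least $C$ from these subspaces,
$$\sum_{\pi\in\Pi_\varphi(G)}\dim\Hom_H(\pi,\psi\circ\ell)=\frac{1+\varepsilon(\frac12,\rho_X\circ\varphi,\psi)}2.$$
When the root number is $1$, the distinguished member is the one whose coadjoint orbit $G\cdot j\xi$ contains a form restricting to $d\ell$ on $\fr h$.
\end{theo}

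\begin{proof}
Let $c\in\fr c^\circ(k)$ be the image of $\xi$. Embed $H$ in $\G=G\times k$ by $h\mapsto(h,-\ell(h))$. By Lemmas \ref{yu} and \ref{torsor} and Corollary \ref{free}, the multiplicity of $\pi_{(jT,\vartheta_j)}$ is the number of $H(k)$-orbits in $\mathcal Z_c(k)\cap G(k)\cdot j\xi$. The orbits $G(k)\cdot j\xi$ partition the rational points of the geometric orbit of $\xi$. So the left side is $(1+\inv_k(c))/2$.

By Proposition \ref{signs}, it remains to see that the root number is $e_k(c)$. Put $\psi_\lambda=\psi\circ\tr_{k_\lambda/k}$. Inductivity in degree zero gives
$$\varepsilon(\tfrac12,\rho_X\circ\varphi,\psi)=\varepsilon(\tfrac12,\mathbb C[\Theta],\psi)\prod_{\lambda\in\Theta/\Gal}\varepsilon(\tfrac12,\chi_\lambda,\psi_\lambda).$$
Two opposite orbits contribute $\chi_\lambda(-1)$, both here and in $e_k(c)$.

Let $\lambda$ be symmetric. Write $\chi_\lambda=\chi'\mu$, with $\mu$ tame and $\chi'$ trivial on $k_{\pm\lambda}^\times$. The Fr\"ohlich--Queyrut theorem \cite{FQ} says that $\varepsilon(\frac12,\chi',\psi_\lambda)$ is the value of $\chi'$ at any non-zero element of trace $0$. So it is $\chi'(a_\lambda)^{-1}$. We also have $\chi'(\exp x)=\psi_\lambda(a_\lambda x)$ on a fixed neighbourhood of $0$, and $|a_\lambda|$ is large. Deligne's twisting formula \cite[4.16]{De} then gives
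$$\varepsilon(\tfrac12,\chi'\mu,\psi_\lambda)=\mu(a_\lambda)^{-1}\varepsilon(\tfrac12,\chi',\psi_\lambda)=\chi_\lambda(a_\lambda)^{-1}.$$
This is the contribution of $\lambda$ to $e_k(c)$.
\end{proof}

For a given torus $T$, the proportion of characters of depth at most $r$ covered by Theorem \ref{eps} tends to $1$ as $r\to\infty$.

\begin{thebibliography}{99}
\bibitem{DR} S. DeBacker and M. Reeder, \emph{On some generic very cuspidal representations}, Compos. Math. \textbf{146} (2010), 1029--1055.
\bibitem{De} P. Deligne, \emph{Les constantes des \'equations fonctionnelles des fonctions $L$}, Lecture Notes in Math. 349, Springer, 1973, 501--597.
\bibitem{Du} M. Duflo, \emph{Construction de repr\'esentations unitaires d'un groupe de Lie}, Harmonic analysis and group representations, Liguori, 1982.
\bibitem{DV} M. Duflo and M. Vergne, \emph{Kirillov's formula and Guillemin--Sternberg conjecture}, C. R. Math. Acad. Sci. Paris \textbf{349} (2011), 1213--1217.
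\bibitem{FK} J. Fintzen and T. Kaletha, \emph{Supercuspidal representations and types via double covers and the Fourier--Weil representation}, arXiv:2611.31396.
\bibitem{FQ} A. Fr\"ohlich and J. Queyrut, \emph{On the functional equation of the Artin $L$-function for characters of real representations}, Invent. Math. \textbf{20} (1973), 125--138.
\bibitem{GS} V. Guillemin and S. Sternberg, \emph{Geometric quantization and multiplicities of group representations}, Invent. Math. \textbf{67} (1982), 515--538.
\bibitem{HM} J. Hakim and F. Murnaghan, \emph{Distinguished tame supercuspidal representations}, Int. Math. Res. Pap. (2008), arXiv:0709.3506.
\bibitem{Ho} R. Howe, \emph{Tamely ramified supercuspidal representations of $GL_n$}, Pacific J. Math. \textbf{73} (1977), 437--460.
\bibitem{Ka} T. Kaletha, \emph{Regular supercuspidal representations}, J. Amer. Math. Soc. \textbf{32} (2019), 1071--1170.
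\bibitem{Kn} F. Knop, \emph{On the set of orbits for a Borel subgroup}, Comment. Math. Helv. \textbf{70} (1995), 285--309.
\bibitem{LS} R. P. Langlands and D. Shelstad, \emph{On the definition of transfer factors}, Math. Ann. \textbf{278} (1987), 219--271.
\bibitem{LM} H. Y. Loke and J.-J. Ma, \emph{Local theta correspondences between supercuspidal representations}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{51} (2018), 927--991.
\bibitem{Ma} K. Maktouf, \emph{Le caract\`ere de la repr\'esentation m\'etaplectique et la formule du caract\`ere pour certaines repr\'esentations d'un groupe de Lie presque alg\'ebrique sur un corps $p$-adique}, J. Funct. Anal. \textbf{164} (1999), 249--339.
\bibitem{MT} K. Maktouf and P. Torasso, \emph{Restriction of the metaplectic representation over a $p$-adic field to an anisotropic torus}, arXiv preprint, December 2025.
\bibitem{Me} E. Meinrenken, \emph{Symplectic surgery and the $\mathrm{Spin}^c$-Dirac operator}, Adv. Math. \textbf{134} (1998), 240--277.
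\bibitem{MVW} C. M\oe glin, M.-F. Vign\'eras and J.-L. Waldspurger, \emph{Correspondances de Howe sur un corps $p$-adique}, Lecture Notes in Math. 1291, Springer, 1987.
\bibitem{NV} P. Nelson and A. Venkatesh, \emph{The orbit method and analysis of automorphic forms}, Acta Math. \textbf{226} (2021), 1--209.
\bibitem{Pa} P.-E. Paradan, \emph{Kirillov's orbit method: the case of discrete series representations}, arXiv:1709.00922.
\bibitem{Sa} Y. Sakellaridis, \emph{Spherical functions on spherical varieties}, Amer. J. Math. \textbf{135} (2013), 1291--1381.
\bibitem{Th} T. Thomas, \emph{Weil representation and transfer factor}, Algebra Number Theory \textbf{7} (2013), 1535--1570.
\bibitem{WZ1} C. Wan and L. Zhang, \emph{Periods of automorphic forms associated to strongly tempered spherical varieties}, arXiv:2102.03695.
\bibitem{WZ2} C. Wan and L. Zhang, \emph{Multiplicities for some strongly tempered spherical varieties}, arXiv:2204.07977.
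\bibitem{We} D. Wei, \emph{Strong approximation for a toric variety}, arXiv:1403.1035.
\bibitem{Yu} J.-K. Yu, \emph{Construction of tame supercuspidal representations}, J. Amer. Math. Soc. \textbf{14} (2001), 579--622.
\end{thebibliography}

\end{document}
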